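\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\arabic*),font=\upshape}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathscr{A}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\hD}{\widehat{\mathscr{D}}}
\newcommand{\Db}{\mathscr{D}^{\mathrm b}}
\newcommand{\Dqc}{\mathscr{D}_{\mathrm{qc}}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
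\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rk}{rk}

\title{Function fields of quantized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Artin's birational classification fails for noncommutative smooth proper surfaces, understood as saturated noetherian abelian categories of homological dimension two. For every projective K3 surface $X$ of Picard number at least two, we deform $\Coh(X)$ to such a category. Its function field is a finitely generated division algebra which quantizes $\CC(X)$ and does not occur in Artin's list.
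\end{abstract}

\tableofcontents

\section{Introduction}

There is a great variety of function fields of algebraic surfaces. Their noncommutative counterparts appear to be much scarcer. Over an algebraically closed field $k$, M.~Artin \cite{Ar} listed the known ones:
\begin{enumerate}[label=(\alph*)]
\item division algebras finite over a central field of transcendence degree two;
\item quotient rings of Ore extensions $k(C)[t;\sigma,\delta]$, where $C$ is a curve and $\sigma$ an automorphism of $C$;
\item function fields of three-dimensional Sklyanin algebras.
\end{enumerate}
He conjectured that the list is complete. This conjecture has guided much of the work on noncommutative surfaces (see the survey \cite{SVdB}).

Its meaning depends on what one calls a noncommutative surface. Artin's own formulation concerns graded domains of Gelfand--Kirillov dimension three. The intrinsic approach, also discussed in \cite{SVdB}, dispenses with a coordinate ring. A smooth proper variety of dimension $n$ is then a noetherian Ext-finite abelian category of homological dimension $n$, and algebraicity is expressed by asking that its derived category be \emph{saturated}: every cohomological functor of finite type is representable \cite{BK}. This condition excludes, for instance, compact complex surfaces without curves \cite{BVdB}. In dimension one the two approaches agree. Indeed, Reiten and Van den Bergh \cite{RVdB} proved that the connected examples come from finite-dimensional algebras or from hereditary orders on projective curves. To our knowledge, it has remained open whether Artin's list accounts for the function fields of the two-dimensional examples.

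K3 surfaces are the natural test case, since they carry Poisson structures but do not contribute to (b) or (c). The usual way to make a quantization algebraic is to deform a homogeneous coordinate ring \cite{Ko}, and on a K3 surface this meets obstructions in $H^2(X,\cO_X)$. Formal quantizations exist as DQ-algebroids \cite{Ko,KS}, and non-archimedean analytic ones were proposed by Soibelman \cite{So}. Neither construction provides a finitely generated function field.

We show that the list is incomplete in the intrinsic setting. Let $X$ be any complex projective K3 surface of Picard number at least two, and let $k$ be the field of Puiseux series in $\hbar$, which is abstractly isomorphic to $\CC$. We deform $\Coh(X)$ to a saturated noetherian $k$-linear category $\C$ of homological dimension two (Theorem \ref{thm:real}). Like the category of modules over the Weyl algebra, it has no points, and its curves are its objects of finite length. The quotient by these objects is the category of finite-dimensional modules over a division algebra $D$ (Theorem \ref{thm:quot}). This algebra is finitely generated, it has a valuation with residue field $\CC(X)$, and its commutator induces the symplectic bracket of $X$. It is of none of the types (a), (b), (c) (Theorem \ref{thm:main}). The surface $\C$ is not projective, as Serre vanishing fails for every sequence of nonzero objects (Proposition \ref{prop:nonproj}). In particular, we make no claim about Artin's conjecture for graded domains.

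The construction starts from Toda's observation \cite{Toda} that a derived equivalence can turn a commutative deformation into a noncommutative one (see also \cite{HMS}). We take an algebraic deformation of $X$ along which a line bundle $L$ does not extend, and we view its special fibre through the spherical twist by $L$. We then use the technique of $\hbar$-completion of Kashiwara--Schapira \cite{KS}, in the $\infty$-categorical form of \cite{SAG,GP}, to lift the standard t-structure. Deformations of t-structures are studied in general in \cite{GLVdB}, and noetherian hearts on K3 surfaces also arise from stability conditions \cite{Br,AP}.

The main difficulty is that there is no ample sequence with which to produce rational functions or to split extensions. We replace it by line bundles of degree $g-1$ on curves of genus $g$. A dimension count on the Jacobian shows that the relevant extension classes factor through these bundles modulo $\hbar$, and Nakayama's lemma makes the factorization exact. The resulting localization is analogous to Schofield's localizations of hereditary algebras \cite{Sc}. Finally, we distinguish $D$ from the known algebras by the self-intersection number of the generic point. It would vanish for an algebra of type (b) or (c), and here it equals $c_1(L)^2<0$.

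Section \ref{sec:complete} lifts t-structures along a smooth projective family. Section \ref{sec:K3} introduces $\C$ and the objects we need. In Section \ref{sec:field} we compute the function field and the derived category of $\C$, and in Section \ref{sec:artin} we compare $D$ with Artin's list. An appendix contains the dimension count.

\section{\texorpdfstring{$\hbar$}{h}-complete complexes}\label{sec:complete}

Derived categories are regarded as stable $\infty$-categories, and functors between them are derived. We write $\Db$ for the bounded coherent derived category of a variety, and $\Hom^j(E,F)=\Hom(E,F[j])$.

\subsection{The gr functor}

Set $R=\CC[[\hbar]]$ and $K=\CC((\hbar))$. Let $\Y$ be a smooth projective $R$-scheme with special fibre $i\colon X\to\Y$, and let $\Phi$ be a Fourier--Mukai autoequivalence of $\Dqc(X)$.

An object $E\in\Dqc(\Y)$ is \emph{complete} if $E\simeq\lim_n\cone(\hbar^n\colon E\to E)$. The complete objects form a presentable stable $\infty$-category $\hD$ (see \cite[\S7.3]{SAG} and \cite[\S2.3]{GP}). We consider the adjoint functors
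\[
\gr=\Phi\circ i^*\colon\hD\rightleftarrows\Dqc(X)\colon\iota=i_*\circ\Phi^{-1}.
\]
We have $\iota\gr E\simeq\cone(\hbar\colon E\to E)$, so $\gr$ is conservative. There are also exact triangles $F[1]\to\gr\iota F\to F$. The next lemma is the analogue of the description of coherent DQ-modules in \cite[Theorem 1.6.4]{KS} and \cite[\S3.3]{GP}.

\begin{lemma}\label{lem:perf}
The perfect complexes on $\Y$ are exactly the complete objects $E$ with $\gr E\in\Db(X)$. If $E$ and $F$ are perfect, the $R$-modules $\Hom^j(E,F)$ are finitely generated, and there are exact sequences
\begin{equation}\label{eq:hom}
0\to\Hom^j(E,F)/\hbar\to\Hom^j(\gr E,\gr F)\to\Hom^{j+1}(E,F).
\end{equation}
If $\Hom^{j+1}(\gr E,\gr F)=0$, then $\Hom^{j+1}(E,F)=0$ and every element of $\Hom^j(\gr E,\gr F)$ lifts.
\end{lemma}

\begin{proof}
Let $G$ be a compact generator of $\Dqc(\Y)$. The functor $\RHom(G,-)$ is conservative and preserves limits, so $E$ is complete if and only if $\RHom(G,E)$ is. As $\Y$ is smooth and proper, $E$ is perfect if and only if $\RHom(G,E)$ is perfect over $R$ \cite[Lemma 2.8]{TV}. Finally, a complex of $R$-modules is perfect if and only if it is complete and its reduction modulo $\hbar$ is perfect. This gives the first assertion. The others follow from properness, the triangle $F\to F\to\iota\gr F$, and Nakayama's lemma.
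\end{proof}

\subsection{Lifting the t-structure}

For an object $G$ of an $R$-linear abelian category, $G[\hbar^n]$ and $G/\hbar^n$ denote the kernel and cokernel of $\hbar^n$.

\begin{proposition}\label{prop:t}
There is a bounded t-structure on $\Perf(\Y)$ for which $E$ lies in degrees $\le0$ if and only if $\gr E$ does. Let $\A$ be its heart.
\begin{enumerate}
\item The functor $\iota$ identifies $\Coh(X)$ with the objects of $\A$ killed by $\hbar$.
\item For $E\in\Perf(\Y)$ there are exact sequences
\begin{equation}\label{eq:coh}
0\to H^j(E)/\hbar\to H^j(\gr E)\to H^{j+1}(E)[\hbar]\to0.
\end{equation}
\item If $G\in\A$ and $G/\hbar=0$, then $G=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The subcategory $\hD^{\le0}=\gr^{-1}(\Dqc^{\le0}(X))$ is presentable and closed under colimits and extensions. It therefore defines a t-structure on $\hD$ \cite[Proposition 1.4.4.11]{HA}. The functor $\iota$ is left t-exact by adjunction. The triangle $F[1]\to\gr\iota F\to F$ shows that it is right t-exact, and fully faithful on hearts. The cohomology sequence of $\cone(\hbar)$ now gives \eqref{eq:coh} for all $E\in\hD$.

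For $G$ in the heart of $\hD$, the cohomology sheaves of $\gr G$ are thus $G[\hbar]$ and $G/\hbar$, in degrees $-1$ and $0$. Hence the objects killed by $\hbar$ are exactly the quasi-coherent sheaves. If $G/\hbar=0$, then $G\in\hD^{\le-1}$, so $G=0$.

Let $E$ be perfect. By \eqref{eq:coh}, the sheaves $H^j(E)/\hbar$ and $H^j(E)[\hbar]$ are coherent, and they vanish for almost all $j$. So the $H^j(E)$ are perfect by Lemma \ref{lem:perf}, and almost all are zero. An object of $\hD$ without cohomology is zero, by \eqref{eq:coh} and conservativity. Hence $E$ is bounded and its truncations are perfect.
\end{proof}

\begin{definition}
A \emph{lattice} is an object $G\in\A$ with $G[\hbar]=0$, or equivalently a perfect complex $G$ such that $\gr G$ is a sheaf. A subobject $G'$ of a lattice $G$ is \emph{primitive} if $G/G'$ is a lattice. In that case $\gr G'$ is a subsheaf of $\gr G$.
\end{definition}

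\subsection{Torsion and supports}

\begin{lemma}\label{lem:tors}
For $G\in\A$, the chain $G[\hbar^n]$ stabilizes at a subobject $G_\hbar$. The quotient $G/G_\hbar$ is a lattice, and $G_\hbar/\hbar$ embeds in $G/\hbar$.
\end{lemma}

\begin{proof}
The images of the $G[\hbar^n]$ in the coherent sheaf $G/\hbar$ stabilize at some $n_0$. After dividing by $G[\hbar^{n_0}]$, we may assume that $G[\hbar^n]\subset\hbar G$ for all $n$. The maps $\hbar\colon G[\hbar^{n+1}]\to G[\hbar^n]$ are then surjective, and we must show that $F=G[\hbar]$ is zero.

Let $T$ be the limit in $\hD$ of the tower $(G[\hbar^n],\hbar)$. Truncating the tower $\cone(\hbar^n\colon G\to G)$ and passing to the limit gives a triangle
\[
T[1]\to G\to\lim G/\hbar^n.
\]
Its last two terms lie in $\hD^{\ge0}$, hence so does $T[1]$. On the other hand, the cone of $\hbar$ on $G[\hbar^n]$ has cohomology $F$ in degrees $-1$ and $0$. The transition maps are zero in degree $-1$ and invertible in degree $0$. Therefore $\gr T\simeq F$, and $T[1]\in\hD^{\le-1}$. It follows that $T=0$ and $F=0$. The last assertion follows from the snake lemma.
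\end{proof}

For a point $x\in X$, not necessarily closed, let $\cS_x\subset\A$ consist of the objects $G$ with $(G/\hbar)_x=0$.

\begin{lemma}\label{lem:supp}
The subcategory $\cS_x$ is a Serre subcategory. A perfect complex $E$ satisfies $(\gr E)_x=0$ if and only if all $H^j(E)$ lie in $\cS_x$.
\end{lemma}

\begin{proof}
Let $G\in\cS_x$. By Lemma \ref{lem:tors}, $G_\hbar$ has a finite filtration by quotients of $G_\hbar/\hbar$, and these vanish at $x$. So $G[\hbar]$ vanishes at $x$, and $(\gr G)_x=0$. Thus $\cS_x$ has the two-out-of-three property for short exact sequences. It is clearly closed under quotients, so it is a Serre subcategory. The second assertion follows from this and \eqref{eq:coh}.
\end{proof}

\subsection{The generic fibre}

Set $R_m=\CC[[\hbar^{1/m}]]$ and $K_m=\CC((\hbar^{1/m}))$. Let $k=\bigcup_mK_m$ and $Y=\Y_k$. Since $\Y$ is regular, $\Db(\Y_K)$ is obtained from $\Perf(\Y)$ by inverting $\hbar$ in the morphism groups. It inherits a bounded t-structure, whose heart consists of the generic fibres of lattices by Lemma \ref{lem:tors}. The same holds over each $R_m$, and base change preserves lattices.

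In the limit we obtain a bounded t-structure on $\Db(Y)$, whose heart we denote by $\C$. Any finite collection of objects and morphisms is defined over some $K_m$, and we replace $R$ by $R_m$ without comment when necessary. With this convention, every subobject of the generic fibre $G_k$ of a lattice $G$ comes from a primitive subobject of $G$.

\section{Quantized K3 surfaces}\label{sec:K3}

\subsection{The family}

From now on $X$ is a complex projective K3 surface of Picard number at least two. Fix a very ample line bundle $\cO(1)$, of class $h$, and a nontrivial line bundle $L$ with $L\cdot h=0$. Then $L^2=-2d$ with $d\ge1$.

The deformation space of $(X,h)$ is smooth, and its tangent space is the annihilator of $h$ in $H^1(X,T_X)$ (see \cite{Hu}). Choose a tangent vector $\kappa$ with $\kappa\cup c_1(B)\ne0$ for every $B\in\Pic(X)$ whose class is not in $\QQ h$. This excludes only countably many hyperplanes. Extend $\kappa$ to a formal arc and algebraize it by means of $h$. This gives a smooth projective family $\Y$ over $R$.

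Every line bundle on $\Y_{R_m}$ restricts on $X$ to a bundle $B$ with class in $\QQ h$. Indeed, the family is constant modulo $\hbar$, and so is the line bundle because $H^1(X,\cO_X)=0$. The obstruction at the next order is $\kappa\cup c_1(B)$. In particular $Y$ is a K3 surface of Picard number one.

We apply Section \ref{sec:complete} to this family and to the spherical twist \cite{ST}
\[
\Phi(F)=\cone\bigl(\RHom(L,F)\otimes L\to F\bigr).
\]

\subsection{Rank and degree}

We use the Mukai pairing $\langle(r,c,s),(r',c',s')\rangle=cc'-rs'-r's$, so that $\chi(E,F)=-\langle v(E),v(F)\rangle$. We have $v(L)=(1,L,1-d)$, and $\Phi$ acts on Mukai vectors by the involution $v\mapsto v+\langle v,v(L)\rangle v(L)$.

For $E\in\Perf(\Y)$, the vector $v(E_k)=v(i^*E)=(r,c,s)$ has $c\in\QQ h$. We define $\rk E$ as the rank of $\gr E$, and $\deg E=c_1(\gr E)\cdot h$. These numbers depend only on $E_k$, since
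\begin{equation}\label{eq:rank}
\rk E=rd-s=\langle v(E_k),w\rangle,\qquad \deg E=c\cdot h,\qquad\text{where } w=(1,0,-d).
\end{equation}

\begin{lemma}\label{lem:nopoints}
If $E$ is perfect and $\gr E$ has finite support, then $E_k=0$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:tors} and \ref{lem:supp}, we may assume that $E$ is a lattice. If $\gr E$ has length $\ell$, then $c_1(i^*E)=-\ell L$. This class lies in $\QQ h$ only if $\ell=0$.
\end{proof}

Let $\T\subset\C$ be the Serre subcategory of objects of rank zero, which we call \emph{torsion} objects.

\begin{proposition}\label{prop:noeth}
A nonzero torsion object has positive degree and finite length. The category $\C$ is noetherian.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma \ref{lem:nopoints} and the additivity of the degree. In an ascending chain of subobjects the rank stabilizes. Dividing by one of its terms, we reduce to a chain of torsion subobjects of $G_k$, for a lattice $G$. They come from primitive subobjects of $G$, so their degrees are bounded by that of the torsion subsheaf of $\gr G$. Hence the chain stabilizes.
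\end{proof}

\subsection{Objects of rank one}\label{sub:objects}

Fix $a>0$ such that $L^{\pm1}(b)$ is very ample and has no higher cohomology for all $b\ge a$. Choose a sufficiently long list of general points of $X$, and extend them to sections of $\Y$. For $b\in\{a,a+1,a+2\}$, let $Z_b$ be the union of the first $h^0(L^{-1}(b))$ sections. For $y\in Z_b$, there is an exact triangle
\begin{equation}\label{eq:PMS}
P_y\to M_b\to S_{b,y},\qquad P_y=\cO_y[-1],\quad M_b=I_{Z_b}(b),\quad S_{b,y}=I_{Z_b\setminus y}(b).
\end{equation}
On $X$ we have $\RHom(L,I_{Z_b}(b))=0$. Consequently $\RHom(L,I_{Z_b\setminus y}(b))$ is spanned by one section $s_y$ of $L^{-1}(b)$, and the $s_y$ form a basis of $H^0(L^{-1}(b))$. It follows that
\[
\gr P_y=L\otimes I_y,\qquad \gr M_b=I_{Z_b}(b),\qquad \gr S_{b,y}=\operatorname{coker}\bigl(s_y\colon L\to I_{Z_b\setminus y}(b)\bigr).
\]
So \eqref{eq:PMS} is a short exact sequence of lattices, of ranks $1$, $1$ and $0$. We set $M=M_a$. As $\gr M$ is torsion-free, $M_k$ has no nonzero torsion subobject.

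\begin{definition}
A perfect complex $E$ is \emph{negative} if $(\gr E)^\vee$ lies in degrees $\le0$ and if, outside a finite set, $\gr E$ is isomorphic to a line bundle of negative degree.
\end{definition}

\begin{lemma}\label{lem:neg}
\leavevmode
\begin{enumerate}
\item For each non-closed point $x\in X$, there is a primitive $E\subset M$ with $M/E\in\cS_x$ and $\deg E<0$.
\item For each primitive $E\subset M$ with $\deg E<0$, there is a morphism $E\to\widetilde E$ such that $\widetilde E$ is negative and $\gr$ of the cone has finite support.
\item Every nonzero subobject of $M_k$ contains the generic fibre of a negative complex.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $L^{-1}(a)$ is very ample, two of the basis elements, say $s_y$ and $s_{y'}$, do not vanish at $x$. Let $E$ be the kernel of $M\to S_{a,y}\oplus S_{a,y'}$. It is primitive and $M/E\in\cS_x$. There is no nonzero map $(P_y)_k\to(P_{y'})_k$, so $E_k$ is a proper subobject of $(P_y)_k$. Hence $\deg E<\deg P_y=0$.

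(2) Apply Section \ref{sec:complete} to the autoequivalence $\Phi'(F)=\Phi(F^\vee)^\vee$. We obtain a second t-structure and a functor $\gr'$ with $\gr'(E^\vee)=(\gr E)^\vee$. As $\gr E$ is a torsion-free sheaf, the cohomology of $(\gr E)^\vee$ in positive degrees has finite support. By \eqref{eq:coh} and Lemma \ref{lem:supp}, so does $\gr'(\tau'_{>0}E^\vee)$. Take $\widetilde E=(\tau'_{\le0}E^\vee)^\vee$.

(3) Intersect the given subobject with one provided by (1). The result has rank one and negative degree. Now apply (2) and Lemma \ref{lem:nopoints}.
\end{proof}

\begin{lemma}\label{lem:On}
For $n\gg0$, the object $\cO_Y(-n)[1]$ lies in $\C$.
\end{lemma}

\begin{proof}
Let $E=\cO_\Y(-n)$. The complex $\RHom(L,\cO_X(-n))$ is concentrated in degree two, of some dimension $e>0$. So the cohomology sheaves of $\gr E$ are $\cO_X(-n)$ in degree $0$ and $L^{\oplus e}$ in degree $1$. By Proposition \ref{prop:t}, $E$ lies in degrees $0$ and $1$, the object $G=H^0(E)$ is a lattice, and there is an exact sequence
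\[
0\to\gr G\to\cO_X(-n)\to T[\hbar]\to0,\qquad T=H^1(E)_\hbar.
\]
Suppose that $G\ne0$. Then $T[\hbar]$ is a torsion sheaf. So is $T/\hbar$, because $\rk T=0$. But $T/\hbar$ embeds in $L^{\oplus e}$, so $T=0$ and $\gr G=\cO_X(-n)$. This gives $c_1(i^*G)=-nh-eL\notin\QQ h$, a contradiction.
\end{proof}

\section{The function field}\label{sec:field}

\subsection{Factorization through curves}

Let $j\colon C\to X$ be a smooth curve of genus $g$ in $|\cO_X(n)|$, and let $\nu\in\Pic^{g-1}(C)$ satisfy $\RG(C,\nu)=0$. The curve lifts to $\Y$ since $H^1(X,\cO_X(n))=0$. The line bundle $L\otimes\nu$ lifts with it, as one sees by lifting the points of a divisor. Let $N(C,\nu)\in\Perf(\Y)$ be the direct image of such a lift. Since $\RHom(L,j_*(L\otimes\nu))=0$, we have
\[
\gr N(C,\nu)=j_*(L\otimes\nu).
\]
Thus $N(C,\nu)$ is a lattice of rank zero. Its generic fibre is simple, by Lemma \ref{lem:nopoints}.

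\begin{proposition}\label{prop:factor}
Let $E$ be negative, and let $T$ be either $M$ or a lattice of rank zero. Let $n\gg0$ and let $C\in|\cO_X(n)|$ be general. There is a dense open subset $U\subset\Pic^{g-1}(C)$ with the following properties, where $N$ stands for a finite direct sum of lattices $N(C,\nu)$ with $\nu\in U$.
\begin{enumerate}
\item $\Hom^1(\gr E,\gr N)=0$ and $\Hom^2(\gr N,\gr T)=0$.
\item Every morphism $\gr E\to(\gr T)(C)|_C$ factors through some $\gr N$.
\item Every morphism $E\to T[1]$ factors through some $N$, and $\Hom^p(E,T)=0$ for $p\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $E_0=\gr E$ and $T_0=\gr T$. The complex $E_0^\vee\otimes T_0$ lies in degrees $\le0$, so for $n\gg0$ Serre vanishing gives
\begin{equation}\label{eq:serre}
\Hom^p(E_0,T_0(C))=0\qquad(p>0).
\end{equation}
As $C$ is general, it contains no associated point of $T_0$, and $j^*E_0=L\otimes A^{-1}$ for a line bundle $A$ of positive degree on $C$. If $T=M$, then $T_0(C)|_C=L\otimes B\otimes K_C$, where $B=L^{-1}(a)|_C$ also has positive degree. If $T$ has rank zero, then $T_0(C)|_C$ has finite length. Define $U$ by the conditions $\RG(\nu)=0$ and $H^1(A\otimes\nu)=0$, together with $H^0(B^{-1}\otimes\nu)=0$ if $T=M$.

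(1) For $N=N(C,\nu)$, the first group is $H^1(A\otimes\nu)$. The second is dual to $\Hom(T_0,j_*(L\otimes\nu))$, which vanishes in both cases.

(2) If $T=M$, this is Lemma \ref{lem:curve}. Otherwise, take a general effective divisor of degree $g-1+\deg A\ge g$ on $C$. It avoids the support of $T_0$, and it is the divisor of a section of $A\otimes\nu$ with $\nu\in U$. Every map $j^*E_0\to T_0(C)|_C$ factors through this section.

(3) We have $\Hom^p(E_0,T_0(C)|_C)=0$ for $p>0$. Together with \eqref{eq:serre} and Lemma \ref{lem:perf}, this gives the vanishing for $p\ge2$. By \eqref{eq:serre} and (2), every morphism $E_0\to T_0[1]$ is a composite
\[
E_0\to\gr N\to T_0[1].
\]
By (1) and Lemma \ref{lem:perf}, both arrows lift to $\Perf(\Y)$. The morphisms which factor through some $N$ therefore form an $R$-submodule of $\Hom^1(E,T)$ which surjects onto $\Hom^1(E_0,T_0)$. By \eqref{eq:hom} and Nakayama's lemma, it is the whole module.
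\end{proof}

\subsection{The quotient by torsion objects}

The object $M_k$ has rank one, so it is simple in $\C/\T$. Hence
\[
D=\End_{\C/\T}(M_k)
\]
is a division algebra over $k$. Let $\D_\T\subset\Db(Y)$ be the subcategory of complexes with cohomology in $\T$, and let $\rho\colon\Db(Y)\to\cQ=\Db(Y)/\D_\T$ be the Verdier quotient. It inherits a bounded t-structure with heart $\C/\T$, for which $\rho$ is t-exact (see \cite[\S2]{AGH}).

\begin{theorem}\label{thm:quot}
There is a t-exact equivalence $\cQ\simeq\Perf(D)$ sending $M_k$ to $D$. In particular, $\C/\T$ is the category of finite-dimensional right $D$-modules, and rank corresponds to dimension. The torsion objects are exactly the objects of finite length.
\end{theorem}

\begin{proof}
Call $S\in\Db(Y)$ \emph{negligible} if every morphism $E\to S$, with $0\ne E\subset M_k$, vanishes on some nonzero subobject of $E$. Negligible objects are closed under extensions.

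Let $T\in\T$. Then $T[p]$ is trivially negligible for $p<0$. For $p=0$, one takes the kernel. For $p>0$, we may assume by Lemma \ref{lem:neg} that $E$ is the generic fibre of a negative complex. By Proposition \ref{prop:factor}, the morphism then factors through a torsion object, and again we take the kernel. So every object of $\D_\T$ is negligible. The same argument shows that $M_k[p]$ is negligible for $p\ne0$.

A morphism $M_k\to M_k[p]$ in $\cQ$ is given by a roof $M_k\leftarrow F\to M_k[p]$, whose left arrow has its cone in $\D_\T$. As this cone is negligible, the inclusion of some nonzero $E\subset M_k$ factors through $F$. If $p\ne0$, the composite $E\to M_k[p]$ vanishes after shrinking $E$. Since $E\to M_k$ is invertible in $\cQ$, we obtain $\Hom^p_\cQ(M_k,M_k)=0$ for $p\ne0$. So $M_k$ generates a thick subcategory of $\cQ$ equivalent to $\Perf(D)$.

By \eqref{eq:PMS}, we have $P_y\simeq M_b$ in $\cQ$ for all $y\in Z_b$. The sets $Z_b$ have a common element, so all these objects are isomorphic to $M_k$. As $\cO(b)$ is an extension of $\cO_{Z_b}$ by $M_b$, the thick subcategory contains $\cO_Y(a)$, $\cO_Y(a+1)$ and $\cO_Y(a+2)$. These generate $\Db(Y)$ \cite[Theorem 4]{Or}. Hence $\cQ\simeq\Perf(D)$, and the equivalence is t-exact because $M_k$ lies in the heart.

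It remains to see that an object of positive rank has infinite length. Such an object has a subquotient isomorphic to a nonzero subobject of $M_k$, so it suffices to show that $M_k$ has no simple subobject. By Lemma \ref{lem:neg}, a simple subobject would be of the form $E_k$ with $E$ negative. In the proof of Proposition \ref{prop:factor} we have $H^0(A\otimes\nu)\ne0$, and a nonzero section lifts to a nonzero map $E_k\to N(C,\nu)_k$. Its kernel is a proper nonzero subobject.
\end{proof}

\subsection{The derived category}

\begin{theorem}\label{thm:real}
The realization functor $\Db(\C)\to\Db(Y)$ is an equivalence. In particular, $\C$ is Ext-finite of homological dimension two, and $\Db(\C)$ is saturated with Serre functor $[2]$.
\end{theorem}

\begin{proof}
Let $E,F\in\C$. By Serre duality, $\Hom^p(E,F)=0$ for $p>2$. By \cite[Proposition 3.1.16]{BBD}, it suffices to show that each $e\in\Hom^2(E,F)$ is killed by an epimorphism $E'\to E$. This property of $F$, for all $E$ and $e$, is stable under extensions. So we may assume that $F$ is torsion or torsion-free. It is also enough to kill $e$ by a monomorphism $F\to F'$. Indeed, $e$ then factors through a class in $\Hom^1(E,F'/F)$, and the corresponding extension provides $E'$.

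Suppose that $F$ is torsion, and let $E_{\mathrm t}$ be the maximal torsion subobject of $E$. Let $N=N(C,\nu)_k$, with $C$ of degree so large that $N$ is not a composition factor of $F\oplus E_{\mathrm t}$. On the Serre subcategory generated by $F\oplus E_{\mathrm t}$, both $\Hom(N,-)$ and $\Hom^2(N,-)$ vanish. Moreover, $\dim\Hom^1(N,T)=C\cdot c_1(\gr T)>0$ for $T\ne0$. So $\Hom^1(N,-)$ is exact and faithful there. Form the universal extension
\[
0\to F\to F'\to\Hom^1(N,F)\otimes_kN\to0.
\]
A map $F'\to E$ takes values in $E_{\mathrm t}$. Its restriction $F\to E_{\mathrm t}$ induces zero on $\Hom^1(N,-)$, and so is zero. By Serre duality, $\Hom^2(E,F)\to\Hom^2(E,F')$ is zero.

Suppose now that $F$ is torsion-free. The t-structure extends to $\Dqc(Y)=\Ind\Db(Y)$, compatibly with filtered colimits and with heart $\Ind\C$ \cite[\S2]{AGH}. The extension of $\rho$ has a fully faithful, left t-exact right adjoint $\rho^R$. Set $\Theta=\rho^R\rho F$. By Theorem \ref{thm:quot},
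\begin{equation}\label{eq:theta}
\Hom^p(G,\Theta)=0\qquad(G\in\C,\ p\ne0).
\end{equation}
Taking $G=\cO_Y(-n)[1]$, as Lemma \ref{lem:On} allows, we find that $\RG(Y,\Theta(n))$ is concentrated in degree $-1$ for $n\gg0$. The sections of $\Theta$ over the complement of a hyperplane are the colimit of these complexes, so $\Theta[-1]$ is a quasi-coherent sheaf on $Y$. It has a left resolution by direct sums of bundles $\cO_Y(-n)$ with $n\gg0$. By Lemma \ref{lem:On} again, $\Theta$ lies in degrees $\le0$ for our t-structure. Thus $\Theta\in\Ind\C$.

The kernel of the unit $F\to\Theta$ is torsion, hence zero. As $\C$ is noetherian, $\Theta$ is a filtered union of objects $F'\in\C$ containing $F$. By \eqref{eq:theta} and the compactness of $E$, the class $e$ dies in one of them.

The last assertions follow, since $\Db(Y)$ is saturated \cite{BK} and $Y$ is a K3 surface.
\end{proof}

\begin{proposition}\label{prop:nonproj}
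There is an object $G\in\C$ such that $\Ext^1(E,G)\ne0$ for every nonzero $E\in\C$.
\end{proposition}

\begin{proof}
Let $Z'$ be a union of $h^0(L(a))$ general sections, and set $M'=I_{Z'}(a)^\vee$. By Serre duality $\RHom(L,i^*M')=0$, so $\gr M'=i^*M'$. Its cohomology outside degree zero has finite support. Hence $M'_k\in\C$, by \eqref{eq:coh} and Lemmas \ref{lem:supp} and \ref{lem:nopoints}. Take $G=(M\oplus M'\oplus P_y)_k$. The three summands have Mukai vectors $(1,\pm ah,d-1)$ and $(0,0,-1)$. By \eqref{eq:rank},
\begin{align*}
\chi(E,M_k)+\chi(E,M'_k)+(4d-2)\,\chi(E,(P_y)_k)&=-2\rk E,\\
\chi(E,M_k)-\chi(E,M'_k)&=-2a\deg E.
\end{align*}
If $\Ext^1(E,G)=0$, the three Euler characteristics are nonnegative, hence zero. Then $\rk E=\deg E=0$, and $E=0$.
\end{proof}

\subsection{Reduction modulo \texorpdfstring{$\hbar$}{h}}

Let $D_m$ be the division algebra defined like $D$, but over $K_m$. Then $D=\bigcup_mD_m$. For a non-closed point $x\in X$, set $V_x=\End_{\A/\cS_x}(M)$. By Lemma \ref{lem:supp}, a morphism of $\A$ becomes invertible in $\A/\cS_x$ exactly when its image under $\gr$ is invertible at $x$. Since $(\gr M)_x$ is free of rank one, we obtain a ring homomorphism $V_x\to\cO_{X,x}$ which reflects units. Let $\eta$ be the generic point of $X$.

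\begin{proposition}\label{prop:val}
Each $V_x$ is a subring of $V_\eta$, and $V_x/\hbar V_x\simeq\cO_{X,x}$. The ring $V_\eta$ is the ring of a discrete valuation on $D_1$, with uniformizer $\hbar$ and residue field $\CC(X)$.
\end{proposition}

\begin{proof}
The lattice $M$ has no nonzero subobject in $\cS_x$. So $V_x$ is the union in $D_1$ of the finitely generated $R$-modules $\Hom(E,M)$, over the subobjects $E\subset M$ with $M/E\in\cS_x$. In particular $V_\eta[1/\hbar]=D_1$. If $\gr\varphi$ vanishes at $x$ for some $\varphi\colon E\to M$, then $\gr\varphi=0$ because $\gr M$ is torsion-free, and $\varphi$ is divisible by $\hbar$ in $\Hom(E,M)$. Thus the kernel of $V_x\to\cO_{X,x}$ is $\hbar V_x$, and every nonzero element of $D_1$ is a power of $\hbar$ times a unit of $V_\eta$. It remains to prove that $V_x\to\cO_{X,x}$ is surjective.

Call a morphism of perfect complexes an \emph{$x$-equivalence} if its image under $\gr$ is invertible at $x$. Lemma \ref{lem:neg} gives a negative complex $E$ joined to $M$ by $x$-equivalences. Apply Proposition \ref{prop:factor} to $E$ and $T=M$, choosing $C$ so that $x\notin C$. Any morphism $f\colon\gr E\to(\gr M)(C)$ then defines an element of $\cO_{X,x}$. We claim that it lifts to $V_x$.

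The restriction $\gr E\to(\gr M)(C)|_C$ of $f$ factors through some $\gr N$. Pull back the extension
\[
0\to\gr M\to(\gr M)(C)\to(\gr M)(C)|_C\to0
\]
to $\gr N$. By Proposition \ref{prop:factor}(1), the result lifts to an extension $M\to M^+\to N$. By construction, $f$ factors through a morphism $f^+\colon\gr E\to\gr M^+$. By \eqref{eq:hom}, the obstruction to lifting $f^+$ lies in $\Hom^1(E,M^+)$. It comes from $\Hom^1(E,M)$, since $\Hom^1(E,N)=0$. Hence it factors through a morphism $E\to N'$ as in Proposition \ref{prop:factor}(3). Let $E^-$ be the fibre of this morphism. Then the restriction of $f^+$ to $\gr E^-$ lifts, and we obtain a diagram
\[
E\longleftarrow E^-\longrightarrow M^+\longleftarrow M
\]
whose outer arrows are $x$-equivalences. For each complex involved, the cohomology objects outside degree zero lie in $\cS_x$. Applying $H^0$ therefore gives the required element of $V_x$.

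Finally, by Serre's theorems, any given element of $\cO_{X,x}$ is a quotient $f_1/f_2$ of two such morphisms for $n\gg0$, with $f_2$ invertible at $x$. A lift of $f_2$ is a unit of $V_x$, so $f_1/f_2$ lifts.
\end{proof}

\section{Comparison with Artin's list}\label{sec:artin}

\subsection{The self-intersection of the generic point}

For a $k$-algebra $S$, set $S^{\mathrm e}=S^{\mathrm{op}}\otimes_kS$. For a perfect complex $\cP$ of right $\cO_Y\otimes_kS$-modules, with dual $\cP^\vee$ over $\cO_Y\otimes_kS$, set
\[
B(\cP)=\RG(Y,\cP^\vee\otimes_{\cO_Y}\cP)\in\Perf(S^{\mathrm e}).
\]
This construction commutes with extension of scalars, and the class of $B(\cP)$ in $K_0$ depends only on that of $\cP$.

By derived Morita theory \cite{To}, the functor $\rho\colon\Db(Y)\to\Perf(D)$ has the form $\rho(E)=\RG(Y,E\otimes\cP)$ for a complex $\cP$ over $\cO_Y\otimes_kD$. This kernel is perfect because $Y$ is smooth \cite[Lemma 2.8]{TV}.

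\begin{lemma}\label{lem:kernel}
The total cohomology of $B(\cP)$ has dimension one as a right $D$-module. The division algebra $D$ is finitely generated over $k$.
\end{lemma}

\begin{proof}
By Serre duality, $\rho^R(D)\simeq\cP^\vee[2]$. As $\rho^R$ is fully faithful, $B(\cP)[2]\simeq\rho\rho^R(D)\simeq D$.

The perfect complex $\cP$ descends to a finitely generated division subalgebra $D'\subset D$. So $\rho\simeq\rho'\otimes_{D'}D$ for a functor $\rho'\colon\Db(Y)\to\Perf(D')$, which also kills $\D_\T$. Hence the isomorphism $\End_\cQ(M_k)\to\End_D(\rho M_k)$ factors through $\End_{D'}(\rho'M_k)$. Since $\rho'M_k$ is one-dimensional, the inclusion $D'\subset D$ is surjective.
\end{proof}

\begin{proposition}\label{prop:ore}
Suppose that $D$ has a valuation $D^\times\to\ZZ$, possibly zero, which is trivial on $k$ and has a commutative residue field $F$. Then $D^{\mathrm e}$ is a domain, but not an Ore domain.
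\end{proposition}

\begin{proof}
The graded ring of the valuation is $F$ or a skew Laurent ring $F[t^{\pm1};\sigma]$. So the graded ring of the tensor product filtration on $D^{\mathrm e}$ is an iterated skew Laurent extension of $F\otimes_kF$. This is a domain, since $k$ is algebraically closed. Thus the filtration comes from a valuation on $D^{\mathrm e}$, and $D^{\mathrm e}$ is a domain.

Let $O\subset D$ be the valuation ring. It is a local principal ideal domain. On affine open sets, $\cO_Y\otimes O$ and $\cO_Y\otimes D$ are therefore noetherian of finite global dimension, and every coherent module over the second sheaf is the localization of a coherent module over the first. Applying this to the cohomology sheaves of $\cP$, we obtain a perfect complex $\widetilde\cP$ over $\cO_Y\otimes O$ whose localization has the same class in $K_0$ as $\cP$.

Let $P\in\Db(Y_F)$ be the reduction of $\widetilde\cP$. Over a local ring, a perfect complex is a bounded complex of finite free modules. Comparing the Euler characteristics of $\RG(Y,E\otimes\widetilde\cP)$ over $D$ and over $F$ thus gives
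\[
\chi(Y_F,E\otimes P)=\rk E=\langle v(E),w\rangle\qquad(E\in\Db(Y)).
\]
The Picard group of $Y$ does not change under field extension, so $v(P)=-w$.

Assume now that $D^{\mathrm e}$ is an Ore domain, with division ring of fractions $Q$. The valuation extends to $Q$, and its valuation ring $W$ contains $O^{\mathrm e}$. The map from $O^{\mathrm e}$ to the residue division ring of $W$ factors through the fraction field $F'$ of $F\otimes_kF$. We compute the Euler characteristic of $B(\widetilde\cP)\otimes_{O^{\mathrm e}}W$ in two ways.

By Lemma \ref{lem:kernel}, every cohomology class of $B(\cP)$ has a nonzero annihilator in $D^{\mathrm e}$. Here we use that $D\ne k$, by Proposition \ref{prop:val}. So the Euler characteristic over $Q$ is zero. Over the residue ring it equals $\chi(P_1,P_2)$, where $P_1$ and $P_2$ are the two pullbacks of $P$ to $Y_{F'}$. But
\[
\chi(P_1,P_2)=-\langle w,w\rangle=-2d\ne0,
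\]
a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $X$ be a complex projective K3 surface of Picard number at least two, and let $k$ be the field of Puiseux series in $\hbar$. There are a $k$-linear abelian category $\C$ and a division algebra $D$ over $k$ with the following properties.
\begin{enumerate}
\item The category $\C$ is noetherian, Ext-finite and of homological dimension two. Its derived category is equivalent to that of a K3 surface, and in particular is saturated.
\item The quotient of $\C$ by its objects of finite length is the category of finite-dimensional $D$-modules.
\item The division algebra $D$ is finitely generated, with centre $k$. It is homologically smooth and bimodule Calabi--Yau of dimension two.
\item The valuation of $k$ extends to a valuation $D^\times\to\QQ$ with residue field $\CC(X)$. For some integer $n\ge1$, the operation $\hbar^{-n}(fg-gf)$ preserves the valuation ring and induces the Poisson bracket of a holomorphic symplectic form on $X$.
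\item The algebra $D$ is of none of the types \textup{(a), (b), (c)} of Artin's list.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertions (1) and (2) are Proposition \ref{prop:noeth} and Theorems \ref{thm:real} and \ref{thm:quot}.

(4) Proposition \ref{prop:val}, applied over each $R_m$, gives compatible valuations on the $D_m$ with residue field $\CC(X)$. The subring $R_mV_\eta$ is dense in the valuation ring of $D_m$, since it contains a uniformizer and surjects onto the residue field. The algebra $D$ is not commutative, by Proposition \ref{prop:ore} applied to the zero valuation. By density, neither is $V_\eta$.

Let $n\ge1$ be the largest integer with $[V_\eta,V_\eta]\subset\hbar^nV_\eta$. By density again, $\hbar^{-n}[\ ,\ ]$ preserves the valuation ring of $D$. It induces a nonzero antisymmetric biderivation of $\CC(X)$. Proposition \ref{prop:val} gives $V_x\cap\hbar^nV_\eta=\hbar^nV_x$, so this biderivation preserves $\cO_{X,x}$ for every point $x$ of codimension one. It is therefore a nonzero global section of the trivial line bundle $\Lambda^2T_X$, that is, the inverse of a symplectic form.

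(3) Finite generation is Lemma \ref{lem:kernel}. Homological smoothness and the bimodule Calabi--Yau property pass to localizations of dg categories \cite[Proposition 3.10]{Ke}, and so from $\Db(Y)$ to $D$. Let $z$ be a central element of $D$ in the valuation ring of $D_m$. Its residue Poisson commutes with $\CC(X)$, so it is a constant $c_0$. Repeating the argument with $\hbar^{-1/m}(z-c_0)$, and so on, we find a series $c\in R_m$ such that $z-c$ has arbitrarily large valuation. Hence $z=c$, and the centre of $D$ is $k$.

(5) Type (a) is excluded by (3).

Suppose that $D$ is of type (b). The negative of the degree in $t$ is a valuation with residue field $k(C)$. Moreover, $D^{\mathrm e}$ is noetherian, being a localization of an iterated Ore extension of the noetherian ring $k(C)\otimes_kk(C)$. As a noetherian domain is an Ore domain, this contradicts Proposition \ref{prop:ore}.

Suppose finally that $D$ is the function field of a Sklyanin algebra $S$. By \cite{ATV}, there is a central element $g$ of degree three such that $S/gS$ is a twisted homogeneous coordinate ring of an elliptic curve. The residue field of the $g$-adic valuation of $D$ is the function field of this curve, so $D^{\mathrm e}$ is a domain. Now $D$ is the quotient ring of $A=S[g^{-1}]_0$, which has finite Gelfand--Kirillov dimension. The subring $A^{\mathrm e}\subset D^{\mathrm e}$ is a domain of finite Gelfand--Kirillov dimension, hence an Ore domain. So is its localization $D^{\mathrm e}$, and this again contradicts Proposition \ref{prop:ore}.
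\end{proof}

\appendix

\section{Products of sections on a curve}

\begin{lemma}\label{lem:curve}
Let $C$ be a smooth complex projective curve of genus $g$. Let $A$ and $B$ be line bundles of positive degree, and let $U\subset\Pic^{g-1}(C)$ be a dense open subset. Then the images of the multiplication maps
\[
H^0(A\otimes\nu)\otimes H^0(B\otimes K_C\otimes\nu^{-1})\to H^0(A\otimes B\otimes K_C),\qquad\nu\in U,
\]
span the target.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be the degrees of $A$ and $B$. After shrinking $U$, the two spaces on the left have dimensions $\alpha$ and $\beta$. The triples $(\nu,\Gamma_1,\Gamma_2)$ with $\nu\in U$, $\Gamma_1\in|A\otimes\nu|$ and $\Gamma_2\in|B\otimes K_C\otimes\nu^{-1}|$ then form a variety of dimension $g+\alpha+\beta-2$. By Riemann--Roch, this is also the dimension of $|A\otimes B\otimes K_C|$. The map $(\nu,\Gamma_1,\Gamma_2)\mapsto\Gamma_1+\Gamma_2$ has finite fibres, since an effective divisor has finitely many effective subdivisors and $\Gamma_1$ determines $\nu$. It is therefore dominant, and its image lies in no hyperplane.
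\end{proof}

\end{document}
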